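\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rb}{\bar{\rho}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\title{On newforms of analytic rank one modulo $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
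\begin{document}

\begin{abstract}
We prove that a weight two newform whose mod $2$ Galois representation has non-solvable image is congruent modulo $2$ to a newform of analytic rank one, with no increase of the level. This holds over every totally real field, provided the form comes from a Shimura curve in the usual way. For prime level over $\Q$ we obtain the same conclusion for all newforms of root number $-1$, apart from one dihedral case that only occurs at levels $N\equiv 7 \pmod 8$.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Let $F$ be a totally real field. By a newform we always mean a Hilbert newform over $F$ of parallel weight two and trivial character. The order of vanishing of $L(f,s)$ at $s=1$ is the \emph{analytic rank} of the newform $f$. It is expected to equal $1$ for almost all $f$ of root number $-1$. Fix an embedding $\overline{\Q}\to\overline{\Q}_2$, so that $f$ has a semisimple residual representation
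\[ \rb_f: G_F\rightarrow \mathrm{SL}_2(\overline{\F}_2). \]
Two newforms are \emph{congruent modulo $2$} if these representations are isomorphic. We ask whether a given congruence class contains a form of analytic rank one. Quadratic twists stay in the class, so the question is about what happens when the level is not allowed to grow. We have not seen it posed in print.

At large prime level a positive proportion of the newforms have analytic rank one \cite{KMV}, but averaging does not isolate a congruence class. Calegari and Emerton \cite{CE} showed that an elliptic curve of odd modular degree has even analytic rank. Kazalicki and Kohen \cite{KK} showed that it has rank $0$, by reading the parity of a pairing off a CM point and applying a special value formula. Martin \cite{Mar} and Le Hung and Li \cite{LL} studied the Atkin-Lehner signs that occur in a congruence class. Kriz and Li \cite{KL} propagate the non-vanishing of a Heegner point along congruences modulo $2$, starting from one that is assumed to be indivisible, and the recent $2$-converse theorem for elliptic curves \cite{OA} starts from a hypothesis on the Selmer group. Our main result needs no input of either kind.

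\begin{theorem}\label{thm:1}
Let $f$ be a newform of level $\n$. Assume that $[F:\Q]$ is odd, or that some prime divides $\n$ exactly once. If the image of $\rb_f$ is not solvable, then $f$ is congruent modulo $2$ to a newform of level dividing $\n$ and analytic rank one.
\end{theorem}

There is no condition on the root number of $f$. The form of level $11$ shows that the condition on the image cannot be dropped. The prime $2$ is also essential. The rank three curve of conductor $5077$ has congruence number $2^6\cdot 31$ \cite{Zag}, so modulo $5$, say, it is congruent to no other newform of its level.

The proof compares CM points with quadratic forms on the $2$-torsion of a Jacobian. The fixed points of a Hecke correspondence $t$ are CM points. The Kummer class of their sum is the obstruction to writing the Weil pairing twisted by $t$ as the polar form of a Galois invariant quadratic form. If the congruence class has no member of analytic rank one, all these obstructions vanish, and $\rb_f$ lands in an orthogonal group $\mathrm{O}_2$. The points in question are the Chow-Heegner points of \cite{DRS} and \cite{DLF}, and the obstruction is the one studied in \cite{PS} and \cite{PR}.

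We now fix the notation. Let $B/F$ be a quaternion algebra split at exactly one real place. We take it unramified at all finite places if $[F:\Q]$ is odd, and otherwise ramified at one prime exactly dividing $\n$. Let $X/F$ be the projective Shimura curve for $B^\times/F^\times$ attached to an Eichler order of reduced discriminant $\n$. For $F=\Q$ this is $X_0(N)$. Put $J=\Pic^0(X)$, with principal polarization $\lambda$. Let $\cT$ be its $2$-adic Tate module and $e:\cT\times\cT\to\Z_2(1)\cong\Z_2$ the Weil pairing. The simple quotients of $J$ are abelian varieties $A_g$ attached to newforms $g$ of level dividing $\n$, and $A_f$ occurs with multiplicity one.

Let $\T$ be the intersection of $\End_F(J)$ with the $\Q$-algebra generated by the Hecke operators away from $\n$. It is reduced, and its elements are self-adjoint for $e$. Since $\T$ is saturated, an element of $\T\otimes\Q_2$ that preserves $\cT$ lies in $\T\otimes\Z_2$.

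Choose a prime $\p\nmid 2\n$ with a totally positive generator such that $a_\p(f)$ is a $2$-adic unit. By the Chebotarev theorem this is possible if $\rb_f$ has non-solvable image, or if $F=\Q$ and $\rb_f$ is irreducible. The correspondence
\[ \eta=T_\p-\Nm(\p)-1 \]
sends every divisor to one of degree zero on each geometric component of $X$. Hence it defines a map $\Pic(X)\to J$ and a morphism $\iota:X\to J$, $x\mapsto\eta x$.

All that we need about $L$-functions is contained in the following statement.

\begin{proposition}\label{prop:GZ}
Let $\varphi:J\to A_g$ be a homomorphism over $F$.
\begin{enumerate}
\item Let $y$ be the sum of the conjugates over $K$ of a point of $X$ with CM by $K$. If $\varphi(\eta y)$ has infinite order, then $L(g,s)L(g\otimes\varepsilon_{K/F},s)$ has non-zero derivative at $s=1$.
\item If $A_g(F)$ is infinite, then $L(g,1)=0$.
\end{enumerate}
\end{proposition}

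Part (1) follows from the general Gross-Zagier formula \cite[Theorem~1.2]{YZZ}, applied to the trivial character and a Hecke translate of $\varphi\circ\iota$. That formula has no condition on the ramification or on the test vector. Part (2) is due to Kolyvagin, Logachev and Zhang \cite[Theorem~A]{Zha}.

In the last section we treat solvable images when $F=\Q$ and the level is prime.

\begin{theorem}\label{thm:2}
Let $f\in S_2(\Gamma_0(N))$ be a newform of prime level and root number $-1$. If $\rb_f$ is induced from $\Q(\sqrt{-N})$, assume that it is non-trivial on a decomposition group at $2$. Then $f$ is congruent modulo $2$ to a newform of level $N$ and analytic rank one.
\end{theorem}

The extra assumption can only fail if $2$ splits in $\Q(\sqrt{-N})$, so it is automatic for $N\not\equiv 7\pmod 8$. We have not been able to remove it.

\section{Proof of the main theorem}

In this section $\rb_f$ is irreducible and $\eta$ is as above. A newform \emph{belongs} to a maximal ideal $\m\ni 2$ of $\T$ if its eigenvalues define a point of $\T_\m\otimes\overline{\Q}_2$. Let $\m$ be an ideal to which $f$, or a form congruent to $f$, belongs. Then $\eta$ is a unit in $\T_\m$, and every newform belonging to $\m$ has a Galois conjugate that belongs to $\m$ and is congruent to $f$. We call $\m$ \emph{deficient} if none of the forms that belong to $\m$ and are congruent to $f$ has analytic rank one. A subscript $\m$ denotes the $\m$-component.

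By \cite{Car} there is a representation $\rho:G_F\to\mathrm{GL}_2(\T_\m)$ whose Frobenius traces are the Hecke operators. The map $\T_\m[G_F]\to M_2(\T_\m)$ is onto by Nakayama's lemma, and the action on $\cT_\m$ factors through it, as one checks after inverting $2$. Therefore
\begin{equation}\label{eq:morita}
\cT_\m\cong \T_\m^2\otimes_{\T_\m}M
\end{equation}
for a $\T_\m$-module $M$, with $G_F$ acting through $\rho$. In particular, no non-zero subquotient of $J[2]_\m$ or of $(\T_\m/2)^2$ has trivial Galois action.

\begin{proposition}\label{prop:cm}
Suppose that $\m$ is deficient. Let $Z$ be an $F$-rational divisor that is either canonical or supported on CM points and cusps. Then $(\eta Z)_\m=0$ in $J(F)\otimes\Z_2$.
\end{proposition}
\begin{proof}
The group $(J(F)\otimes\Z_2)_\m$ is torsion free, because $J[2]_\m$ has no invariants. So it is enough to show that $\varphi(\eta Z)$ is torsion for every $\varphi:J\to A_g$, where $g$ belongs to $\m$ and is congruent to $f$.

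Cusps contribute torsion by the Manin-Drinfeld theorem. In $\Pic(X)\otimes\Q$ the canonical class differs from the Hodge class by elliptic points and cusps. Elliptic points are CM points, and $\eta$ kills the Hodge class. Thus we may assume that $Z$ is the Galois orbit of a point with CM by $K$. With $y$ as in Proposition \ref{prop:GZ}, $Z$ is either $y$ or the sum of $y$ and its conjugate. If $\varphi(\eta Z)$ had infinite order, both parts of that proposition would apply. They give $L(g,1)=0$ and $L'(g,1)L(g\otimes\varepsilon_{K/F},1)\neq0$, contrary to the hypothesis.
\end{proof}

Let $\cP$ be the Poincar\'e bundle on $J\times J^\vee$. For $t\in\T$ put
\[ \cL_t=(1,\lambda t)^*\cP\in\Pic(J),\qquad P_t=\eta(\iota^*\cL_t)\in J(F). \]

\begin{proposition}\label{prop:Pt}
If $\m$ is deficient, then $(P_t)_\m=0$ for all $t\in\T$.
\end{proposition}
\begin{proof}
The map $t\mapsto (P_t)_\m$ is additive with values in a torsion free group, so we may assume that $t$ is an integral polynomial in the Hecke correspondences. Consider $(\iota\times\lambda t\iota)^*\cP$ on $X\times X$. Up to a sign fixed by the conventions, its restrictions to $\{x\}\times X$ and $X\times\{x\}$ are both the class of $\eta t\eta x$. By the seesaw principle it is, up to the same sign, the class of the correspondence $\eta t\eta$. Its restriction to the diagonal is $\iota^*\cL_t$.

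A component of a Hecke correspondence, other than the diagonal, meets the diagonal only at cusps and at fixed points of non-central elements of $B^\times$, which are CM points. The diagonal itself restricts to minus the canonical class. Now apply Proposition \ref{prop:cm}.
\end{proof}

\begin{proposition}\label{prop:q}
If $\m$ is deficient, then for every $t\in\T_\m$ there is a $G_F$-invariant function $q_t:J[2]_\m\to\F_2$ such that
\begin{equation}\label{eq:polar}
q_t(x+y)=q_t(x)+q_t(y)+e(x,ty).
\end{equation}
\end{proposition}
\begin{proof}
Only $t$ modulo $2$ matters, so take $t\in\T$. As $\lambda t$ is self-dual, it is the homomorphism $J\to J^\vee$ attached to some symmetric line bundle $\cM$ on $J_{\overline F}$. We have $\cL_t\cong[2]^*\cM\otimes\cM^{-2}\cong\cM^2$. For $\sigma\in G_F$ the bundle $\sigma\cM\otimes\cM^{-1}$ is symmetric and algebraically trivial, so it equals $\lambda(a_\sigma)$ for a cocycle $a_\sigma$ with values in $J[2]$.

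The point $P'=\eta(\iota^*\cM)$ satisfies $2P'=P_t$ and $\sigma P'-P'=\eta^2a_\sigma$. Hence $\eta^2a_\sigma$ represents the Kummer class of $P_t$. By Proposition \ref{prop:Pt}, and since $\eta$ is a unit at $\m$, the $\m$-component of $a_\sigma$ is a coboundary. After twisting $\cM$ by a point of $J^\vee[2]$ we may assume that it is zero.

The action of $[-1]$ on the fibres of $\cM$ over $J[2]$, normalized at the origin, defines a function $q_\cM:J[2]\to\{\pm1\}\cong\F_2$. It satisfies \eqref{eq:polar}, and $q_{\cM\otimes\lambda(a)}(x)=q_\cM(x)+e(x,a)$ for $a\in J[2]$; see \cite[\S2]{Mum} or \cite[\S3]{PR}. Therefore
\[ q_\cM(\sigma^{-1}x)=q_{\sigma\cM}(x)=q_\cM(x)+e(x,a_\sigma). \]
Components at different maximal ideals are orthogonal, so the last term vanishes for $x\in J[2]_\m$.
\end{proof}

Next we assemble the $q_t$ into a single quadratic form. Given a $\T_\m[G_F]$-linear map $j:\T_\m^2\to\cT_\m$, let
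\[ I_j=\{t\in\T_\m : e(jx,tjy)\in2\Z_2 \text{ for all } x,y\},\qquad R_j=\T_\m/I_j. \]

\begin{proposition}\label{prop:O2}
If $\m$ is deficient, then $\rho$ modulo $I_j$ preserves a quadratic form $Q:R_j^2\to R_j$ whose polar form is $\det(x,y)$.
\end{proposition}
\begin{proof}
Since $e(z,tz)=0$ for all $z$ and $t$, we have $e(jx,jy)=\ell(\det(x,y))$ for a $\Z_2$-linear map $\ell:\T_\m\to\Z_2$. The ideal $I_j$ is the largest one on which $\ell$ is even. So $(a,b)\mapsto\ell(ab)\bmod 2$ is a perfect pairing on $R_j$.

We use repeatedly that an invariant additive function on a submodule of $(\T_\m/2)^2$ is zero. This shows that $q_t\circ j$ vanishes on $(I_j/2)^2$, and hence descends to $R_j^2$. It also shows that $q_t\circ j$ is the only invariant function with polar form $\ell(t\det(x,y))$. By this uniqueness, $q_t(jx)$ is additive in $t$, vanishes for $t\in I_j$, and satisfies $q_t(jsx)=q_{ts^2}(jx)$ for $s\in\T_\m$. Define $Q(x)\in R_j$ by
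\[ q_t(jx)=\ell(tQ(x)) \quad\text{for all } t. \]
Then $Q$ is invariant, $Q(sx)=s^2Q(x)$, and $Q(x+y)-Q(x)-Q(y)=\det(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $f$ belong to $\m$, and suppose that $\m$ is deficient. We first find $j$ with $R_j\neq0$.

Let $E$ be the field factor of $\T_\m\otimes\Q_2$ given by $f$, and $\cO_E$ its ring of integers. Since $A_f$ has multiplicity one, $M\otimes_{\T_\m}E$ is a line. Identify it with $E$ so that the image of $M$ lies in $\cO_E$ and some $v\in M$ maps to $1$. By \eqref{eq:morita} we get a map $\mathrm{pr}:\cT\to\cT_\m\to\cO_E^2$. Put $j(x)=x\otimes v$. Choose a $\Z_2$-linear map $\mu:\cO_E\to\Z_2$ with $\mu(1)=1$, and set
\[ \beta(x,y)=\mu\big(\det(\mathrm{pr}\,x,\mathrm{pr}\,y)\big). \]
On the summand $E^2$ of $\cT\otimes\Q_2$, both $e$ and $\beta$ have the form $\Tr_{E/\Q_2}(\alpha\det(x,y))$, with $\alpha\ne0$ in the case of $e$. Hence $\beta(x,y)=e(x,uy)$ for some $u\in E\subset\T_\m\otimes\Q_2$. As $\beta$ is integral and $e$ is perfect, $u$ preserves $\cT$, so $u\in\T_\m$. On the images under $j$ of the standard basis vectors $\beta$ takes the value $1$. Thus $u\notin I_j$ and $R_j\neq0$.

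We can therefore reduce the form of Proposition \ref{prop:O2} modulo $\m$. Over $\overline{\F}_2$ it becomes equivalent to $xy$, and $\rb_f$ permutes its two isotropic lines. So the image of $\rb_f$ is solvable, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

Now $X=X_0(N)$ with $N$ prime, and $f$ is as in Theorem \ref{thm:2}. The ring $\T$ is the full Hecke algebra \cite[II.9.5]{Maz}. It contains the Atkin-Lehner involution $w$, and $wf=f$. Let $\pi:X\to X^+=X/w$, and let $J^+$ be the Jacobian of $X^+$. Since $\pi$ is ramified, $\pi^*:J^+\to J$ is injective. We write $D_p\supset I_p$ for decomposition and inertia groups.

\begin{proposition}\label{prop:shape}
The representation $\rb_f$ is irreducible. If its image is solvable, then it is induced from $K=\Q(\sqrt{N})$ or $K=\Q(\sqrt{-N})$, by a character $\bar\psi$ of odd order that is unramified outside $2$.
\end{proposition}
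\begin{proof}
The group $I_N$ acts unipotently. If $\rb_f$ were reducible, its characters would have odd order and be unramified outside $2$, hence trivial. Then $A_f$ would be a factor of the Eisenstein quotient, on which $w=-1$ \cite[II.14.1, II.17.10]{Maz}.

A finite solvable irreducible subgroup of $\mathrm{SL}_2(\overline{\F}_2)$ is dihedral of twice odd order. By Tate's theorem \cite{Tat}, $\rb_f$ is ramified at $N$. So $I_N$ acts through a reflection and $N$ ramifies in the quadratic field $K$. As $J$ has good reduction at $2$, the upper ramification groups $I_2^u$ with $u>1$ act trivially on $J[2]$ \cite{Fo2}. This excludes $K=\Q(\sqrt{\pm2N})$.
\end{proof}

In the real case we detect a Heegner point on the components of $X^+(\R)$.

\begin{proposition}\label{prop:real}
Theorem \ref{thm:2} holds if $\rb_f$ is induced from $K=\Q(\sqrt N)$.
\end{proposition}
\begin{proof}
Put $\cO=\Z[\sqrt N]$. The character $\bar\psi$ is tame at $2$, and unramified there unless $2$ is inert. So it is a character of $\Pic(\cO)$.

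We define a function $\Phi:X^+(\R)\to\overline{\F}_2$. A non-cuspidal point is given by lattices $\Lambda'\subset\Lambda$ in $\mathbb{C}$ of index $N$. It is real if some antiholomorphic similitude $r$ either preserves both lattices, or satisfies $r\Lambda=\Lambda'$ and $r^2=N$. In the second case $\Lambda$ is an $\cO$-module through $r$. If this module is invertible we put $\Phi=\bar\psi(\Lambda)+\bar\psi(\Lambda)^{-1}$, which is unchanged by $r\mapsto-r$. In all other cases, and at the cusp, we put $\Phi=0$.

This does not depend on the choice of $r$. Indeed, consider the stabilizer of a corresponding point of the upper half plane in the group generated by $\Gamma_0(N)$ and $w$, modulo scalars. If it has odd order, all the choices of $r$ are conjugate up to sign. If it has even order, then multiplication by some purely imaginary number maps $\Lambda$ onto $\Lambda$ or $\Lambda'$. This map anticommutes with $r$, so the module $\Lambda$ is isomorphic to its conjugate and every choice gives $\Phi=0$. The module is constant along the geodesic fixed by $r$, and only geodesics of the first kind reach the cusp. Hence $\Phi$ is locally constant.

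Extend $\Phi$ additively to divisors stable under complex conjugation, ignoring the non-real points. The divisor of a real function has even degree on each component of $X^+(\R)$ (see \cite{GH}), so we obtain a homomorphism $\Phi:J^+(\Q)\to\overline{\F}_2$. Let $p\nmid2N$. In the image of a real point under $T_p$, the sublattices that are not stable under $r$ occur in conjugate pairs, whose contributions cancel. For invertible $\Lambda$ the stable ones are $\mathfrak{q}\Lambda$ and $\bar{\mathfrak{q}}\Lambda$ if $p\cO=\mathfrak{q}\bar{\mathfrak{q}}$, and there are none if $p$ is inert. Therefore
\begin{equation}\label{eq:eigen}
\Phi\circ T_p=a_p(f)\,\Phi .
\end{equation}

Choose an invertible ideal $\fa$ of $\cO$, prime to $2$, with $\bar\psi(\fa)\neq1$. By Dirichlet's theorem for ray classes there is $\gamma\in\fa^{-2}$ such that $\gamma\equiv1\pmod 4$, the number $\gamma/\sqrt N$ is totally positive, and $\gamma\fa^2$ has prime norm $l>N$. Note that $l=-\Nm(\gamma)\Nm(\fa)^2\equiv3\pmod4$. The form $\Tr(\gamma zz'/2\sqrt N)$ on $\fa$ is integral and positive definite of determinant $l$. With an orientation, it makes $\fa$ a lattice in $\mathbb{C}$ with CM by the order of discriminant $-l$ or $-4l$, on which $\sqrt N$ acts as an antiholomorphic similitude. The lattice $\sqrt N\fa$ has CM by the same order. So the pair $\sqrt N\fa\subset\fa$ gives a real Heegner point $x\in X^+$ with $\Phi(x)\neq0$.

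Both orders have odd class number. The Galois orbit of $x$ is thus a quotient of a group of odd order on which complex conjugation acts by inversion, and $x$ is its only real point. Hence $P=\Tr_{\Q(x)/\Q}(x-\infty)$ satisfies $\Phi(P)\neq0$. By \eqref{eq:eigen}, $P$ has a non-zero component at some $\m$ to which a form congruent to $f$ belongs. The same is then true of $\eta\pi^*P$. By Proposition \ref{prop:cm}, this $\m$ is not deficient.
\end{proof}

From now on $\m$ is the ideal to which $f$ belongs, and $R=\T_\m/2\T_\m$. The next statement is a form of the Atkin-Lehner argument of \cite{CE}.

\begin{proposition}\label{prop:w}
We have $w\neq1$ in $R$.
\end{proposition}
\begin{proof}
Otherwise $(1+w)/2$ is an idempotent of the local ring $\T_\m$. It is non-zero at $f$, so $w=1$ on $\cT_\m$. As $\pi^*$ is injective on $J^+$, the module $\cT_\m$ then lies in the image of the Tate module of $J^+$. The pairing $e$ is even on that image, but it is perfect on $\cT_\m$.
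\end{proof}

\begin{proposition}\label{prop:two}
Suppose that $\rb_f$ is non-trivial on $D_2$. Let $R'=R\otimes_kk'$, where $k'\supset\F_4$ is a finite extension of the residue field $k$. If $\rho\otimes R'$ is induced from a character $\psi:G_K\to R'^\times$, then $\psi(I_2\cap G_K)$ has odd order.
\end{proposition}
\begin{proof}
On $G_K$ we have $\rho\otimes R'=\psi\oplus\psi^{-1}$. Assume first that $T_2\notin\m$. Then every form belonging to $\m$ is ordinary at $2$. Let $\epsilon$ be the cyclotomic character, and $\chi:D_2\to\T_\m^\times$ the unramified character given by the unit root. The identity
\[ \big(\rho(\sigma)-\epsilon\chi^{-1}(\sigma)\big)\big(\rho(\tau)-1\big)=0\qquad(\sigma\in D_2,\ \tau\in I_2) \]
holds for each of these forms, and hence over $\T_\m$. Take $\sigma$ with $\rb_f(\sigma)\neq1$. This matrix is not scalar, so the first factor has a unit entry. If $\tau\in I_2\cap G_K$ and $\psi(\tau)^2=1$, then over $R'$ the second factor is the scalar $\psi(\tau)-1$. So $\psi(\tau)=1$.

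Now assume that $T_2\in\m$. By the Eichler-Shimura relation, $J[2]_\m$ extends to a finite flat group scheme over $\Z_2$ that is connected with connected dual. Hence $\rb_f|_{I_2}$ has no trivial constituent. Its two characters are permuted by squaring, so they have order $3$, and $I_2\subset G_K$.

Over the Witt vectors of $\overline{\F}_2$, the generic fibre functor is fully faithful on such group schemes, and its image is closed under subquotients \cite[\S3.3]{Ray}. Those killed by $2$ are classified by finite Honda systems \cite{Fo1}, \cite[\S1]{Con}. Such a system consists of a Dieudonn\'e module $(D,\mathsf F,\mathsf V)$ killed by $2$ and a subspace $L$, with $D=L\oplus\mathsf FD$ and $\mathsf V$ injective on $L$. Both $D$ and $L$ are exact functors.

Apply this to the $I_2$-module $R'(\psi)$. The action of $\F_4\subset R'$ splits $D$ into two eigenspaces $D_0$ and $D_1$, which $\mathsf F$ and $\mathsf V$ interchange. All the simple subquotients of $R'(\psi)$ are isomorphic as $\F_4[I_2]$-modules, and each has $\dim D=2$ and $\dim L=1$. So $L$ has half the dimension of $D$ and lies in one eigenspace, say $D_0$. Since $\mathsf V$ embeds $L$ in $D_1$, we get $L=D_0$ and $\mathsf FD=D_1$. It follows that $\mathsf F$ and $\mathsf V$ kill $D_1$ and map $D_0$ bijectively onto $D_1$. By Lang's theorem $D_0$ has a basis of vectors $x_i$ fixed by $\mathsf V^{-1}\mathsf F$. The system is the direct sum of the subsystems spanned by $x_i$ and $\mathsf Fx_i$. Thus $R'(\psi)$ is a semisimple $I_2$-module, and $\psi(I_2)$ has order $3$.
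\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Theorem \ref{thm:1} and Propositions \ref{prop:shape} and \ref{prop:real}, we may assume that $\rb_f$ is induced from $K=\Q(\sqrt{-N})$. By hypothesis it is not scalar on $D_2$. In this situation $J[\m]$ has dimension two over $\T/\m$. This is Buzzard's theorem \cite{Buz} for $J_1(N)$, and it passes to $J$ because the kernel of $J\to J_1(N)$ is Eisenstein. Hence there is an isomorphism $j:\T_\m^2\to\cT_\m$ of Galois modules. As $e$ is perfect, $R_j=R$.

Suppose that $\m$ is deficient. By Hensel's lemma, the form of Proposition \ref{prop:O2} is equivalent to $xy$ over a suitable ring $R'=R\otimes_kk'$. Over a local ring every isometry of $xy$ is diagonal or antidiagonal. So $\rho\otimes R'$ is induced from a character $\psi:G_K\to R'^\times$.

For $\tau\in I_N$ and a Frobenius element $\sigma\in D_N$, the identities
\[ (\rho(\tau)-1)^2=0,\qquad (\rho(\tau)-1)(\rho(\sigma)+w)=0 \]
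hold for each newform of level $N$, and hence over $\T_\m$. By the first one, $I_N$ acts on $R'^2$ through a cyclic group of order $2$. Its generator $\rho(\tau)$ is antidiagonal, because $N$ ramifies in $K$. So $\psi$ is unramified at $N$, and all the entries of $\rho(\tau)-1$ are units. Taking $\sigma\in G_K$ in the second identity, we get $\psi(\sigma)=w$.

Now view $\psi$ as an idele class character and evaluate it at $\sqrt{-N}$. This number is a uniformizer above $N$ and a unit at all the other finite places. As $K$ is imaginary, we obtain
\[ w\cdot\prod_{v\mid2}\psi_v(\sqrt{-N})=1 . \]
The product has odd order by Proposition \ref{prop:two}, while $w^2=1$. Hence $w=1$ in $R$, which contradicts Proposition \ref{prop:w}.
\end{proof}

\begin{remark}
In the excluded case multiplicity one is not available, and the first identity in the proof of Proposition \ref{prop:two} no longer prevents $I_2$ from acting through a non-trivial scalar. The argument above gives no information there.
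\end{remark}

\end{document}
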